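# Invariant Gibbs dynamics for the hyperbolic sine-Gordon model for all β² < 4π

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove almost sure global well-posedness and invariance of the Gibbs measure for the sine-Gordon wave equation on the two-dimensional torus, for all $0<\beta^2<4\pi$. The result covers both the stochastic damped equation and the Hamiltonian equation. It answers a question of Oh, Robert, Sosoe and Wang; the best previous range was approximately $\beta^2<2.046\pi$. The main step is a random operator estimate for multiplication by imaginary multiplicative chaos on a Banach algebra adapted to the light cone. This estimate fails for every $\beta^2\ge4\pi$.

## 1. Introduction

### 1.1 The problem

Let $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, $\langle n\rangle=(1+|n|^2)^{1/2}$ and $\mathcal H^s=H^s\times H^{s-1}$. Fix $\lambda\in\mathbb R$, $\beta>0$ and $\nu\in\{0,1\}$. The hyperbolic sine-Gordon model is
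$$\partial_t^2u+\nu\partial_tu+(1-\Delta)u+\lambda\sin(\beta u)=\sqrt{2\nu}\,\xi ,$$
where $\xi$ is space-time white noise. For $\nu=0$ it is a Hamiltonian PDE.

Let $\mu$ be the law of $(u_0,u_1)$, where $u_0$ is the Gaussian field with covariance $(1-\Delta)^{-1}$ and $u_1$ is an independent white noise. Such data are distributions, so the equation must be renormalized.

For $\Lambda\in\mathbb N$, let $\Pi_\Lambda$ be a Fourier multiplier whose symbol $\chi_\Lambda:\mathbb Z^2\to[0,1]$ is even, finitely supported, and equal to $1$ for $|n|\le\Lambda/2$. Both smooth and sharp cutoffs are allowed. Put $\gamma_\Lambda=\exp\big(\frac{\beta^2}{2}\mathbb E(\Pi_\Lambda u_0(x))^2\big)$ and consider
$$\partial_t^2u_\Lambda+\nu\partial_tu_\Lambda+(1-\Delta)u_\Lambda+\lambda\gamma_\Lambda\Pi_\Lambda\sin(\beta\Pi_\Lambda u_\Lambda)=\sqrt{2\nu}\,\xi \tag{1.1}$$
with data $(u_0,u_1)$. This is a finite-dimensional Hamiltonian or Langevin system with Lipschitz force, together with decoupled linear equations. It is globally well-posed and preserves
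$$d\rho_\Lambda=\mathcal Z_\Lambda^{-1}\exp\Big(\frac{\lambda\gamma_\Lambda}{\beta}\int_{\mathbb T^2}\cos(\beta\Pi_\Lambda u_0)\,dx\Big)\,d\mu . \tag{1.2}$$
For $\beta^2<4\pi$, the measures $\rho_\Lambda$ converge to the Gibbs measure $\rho$, which is equivalent to $\mu$. The problem is to remove the cutoff in the dynamics.

### 1.2 Previous results

* Oh, Robert, Sosoe and Wang [ORSW2] gave a construction of $\rho$ for $\beta^2<4\pi$ and constructed the invariant dynamics for $\beta^2<2\pi$. They noted that their argument also covers $\nu=0$. In their Remark 1.6 they posed the problem of well-posedness for $2\pi\le\beta^2<4\pi$.
* Gubinelli, Hairer, Oh and Zine [GHOZ, Appendix A] proved pathwise global well-posedness, again for $\beta^2<2\pi$.
* Zine [Zi] constructed the invariant dynamics for $\nu=1$ and
$$\beta^2<2\pi\Big(1+\frac{3\sqrt{241}-41}{122}\Big)\approx2.046\pi .$$
He discovered a gain of half a derivative for the chaos at the level of second moments, and identified $6\pi$ as a critical threshold.

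To my knowledge, [Zi] is the best previous result; see also the accounts in [FZ] and [BDL] from February and October 2026. The local theory for all $\beta$ in [ORSW1] concerns a different problem, with deterministic data and a time-dependent renormalization.

### 1.3 The result

Let $\mathbb P$ be the joint law of data distributed by $\mu$ and an independent noise. Since $\rho$ and $\mu$ are equivalent, "almost surely" means the same for Gibbs data. Let $\Psi$ be the solution of (1.1) with $\lambda=0$.

**Theorem 1.** *Let $0<\beta^2<4\pi$, $\lambda\in\mathbb R$ and $\nu\in\{0,1\}$. There is a global process $u=\Psi+v$, independent of the choice of cutoffs, with the following properties.*

*(a) Almost surely, for all $T<\infty$ and $s<\frac12$,*
$$u_\Lambda-\Psi\to v\quad\text{in }C([0,T]\times\mathbb T^2)\cap C([0,T];H^s)\cap C^1([0,T];H^{s-1}).$$
*In particular, $(u_\Lambda,\partial_tu_\Lambda)\to(u,\partial_tu)$ in $C([0,T];\mathcal H^{-\varepsilon})$ for every $\varepsilon>0$.*

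*(b) Almost surely, for every integer $T\ge1$, the limiting integral equation (6.3) has a unique real solution in the algebra $\mathcal A$ of Section 2. This solution equals $v$ on $[0,T]$.*

*(c) Write $U_t(u_0,u_1,\xi)=(u,\partial_tu)(t)$. If the data have law $\rho$, then $U_t$ has law $\rho$ for every $t\ge0$. For all $t,t'\ge0$, almost surely $U_{t+t'}=U_t\big(U_{t'},\xi(t'+\cdot)\big)$.*

The range $4\pi\le\beta^2<6\pi$ remains open. Section 7 shows that our operator estimate cannot be extended to it.

### 1.4 Method and credit

Our use of flattenings follows Zhao's work on two-speed Klein–Gordon systems [Zh], which separates the Gaussian structure of a random operator from its phase geometry. Distinct propagation speeds make the dangerous interaction nonresonant. The time-correlated Gaussian factors are represented in a Hilbert space, and the operator is bounded through its flattenings before any input is inserted. That work builds on [B96, GKO, DNY]. For the iterated noncommutative Khintchine inequality, see also [HP, BLNH, K].

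The sine-Gordon equation has only one speed, but its nonlinearity creates others. A product of six independent free waves of frequency $M$ has its spectrum spread over a continuum of speeds $|\tau|/|n|$. Only a fraction $O(K/M)$ of that spectrum lies within distance $K$ of any translate of the light cone (Lemma 5). This is loosely analogous to the speed gap in [Zh].

Two further steps are needed.

1. The chaos $\Theta_\Lambda=\gamma_\Lambda e^{i\beta\Pi_\Lambda\Psi}$ has infinite Wiener order. We use the Maurey–Pisier rotation [P] to extract eleven independent waves from one frequency block. In every flattening, at least six of them lie on the same side.
2. The function space must be stable under $v\mapsto e^{i\beta v}$. We intersect a space of Bourgain–Klainerman–Machedon type $X^{1/2,1/2}$ with $B^{1/2}_{4,\infty}\cap L^\infty$, and show that the result is an algebra.

Globalization uses Bourgain's invariant measure argument [B94]. Apart from textbook facts, the proof uses only the noncommutative Khintchine inequality (3.1) and the Strichartz estimate (3.4).

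## 2. The algebra and the main estimate

Put $\alpha=\beta^2/4\pi$ and $\alpha_+=\max(\alpha,\frac12)$. Fix an integer $T\ge1$. Implicit constants may depend on $T,\beta,\lambda$ and fixed exponents, but never on the cutoffs. We write $L^p_\omega$ for $L^p(\mathbb P)$. The letters $K,L,M,N,R$ denote dyadic numbers $\ge1$.

Regard $D=[0,T]\times\mathbb T^2$ as a subset of the torus $G=(\mathbb R/2\pi T\mathbb Z)\times\mathbb T^2$, and extend functions on $D$ by zero. Write $z=(t,x)$. For $\zeta=(\tau,n)\in\widehat G=T^{-1}\mathbb Z\times\mathbb Z^2$, put
$$|\zeta|=|\tau|+|n|,\qquad r(\zeta)=1+|\zeta|,\qquad d(\zeta)=1+\big||\tau|-|n|\big|.$$
Both $r$ and $d$ are $1$-Lipschitz. Let $P_{N,K}$ and $Q_{R,K}$ be the sharp Fourier projections onto
$$E_{N,K}=\{N\le r<2N,\ K\le d<2K\},\qquad A_{R,K}=\{r<2R,\ d<2K\}.$$
The set $E_{N,K}$ is empty unless $K\le N$. The set $A_{R,K}$ has $O(K)$ points above each $n$, and none if $|n|\ge2R$.

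Fix an even smooth function $\varphi:\mathbb R^3\to[0,1]$ that equals $1$ on $\{|\zeta|\le\frac12\}$ and is supported in $\{|\zeta|<1\}$. The multipliers $S_h$ with symbol $\varphi(\zeta/h)$, $h>0$, are uniformly bounded on every $L^q(G)$. Put $P_1=S_1$ and $P_N=S_N-S_{N/2}$ for $N\ge2$.

Let $\mathcal A$ be the Banach space of continuous functions $u:G\to\mathbb C$ with
$$\|u\|_{\mathcal A}=\|u\|_\infty+\sup_NN^{1/2}\|P_Nu\|_4+\sup_{N,K}(NK)^{1/2}\|P_{N,K}u\|_2<\infty . \tag{2.1}$$
This norm is invariant under translations and complex conjugation. We have $H^2(G)\subset\mathcal A\subset L^2_tH^s_x$ for $s<\frac12$. We write $\|\cdot\|_{\mathcal L}$ for the operator norm on $\mathcal A$, and $\|\cdot\|_{\rm op}$ for operator norms between Hilbert spaces.

**Lemma 2.** *We have $\|uv\|_{\mathcal A}\lesssim\|u\|_{\mathcal A}\|v\|_{\mathcal A}$. Consequently, $w\mapsto e^{i\beta w}$ is bounded and Lipschitz on bounded subsets of $\mathcal A$.*

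*Proof.* Suppose both norms are at most $1$. Then $\|u-S_hu\|_4\lesssim h^{-1/2}$ for $h\in2^{\mathbb Z}$, and likewise for $v$. The supremum norm and the terms with $N=1$ are trivial, so let $N\ge2$.

Since $P_N(S_{N/8}u\,S_{N/8}v)=0$, we get
$$\|P_N(uv)\|_4\lesssim\|u-S_{N/8}u\|_4+\|v-S_{N/8}v\|_4\lesssim N^{-1/2}.$$

For $K\le N$, write $u=u^0+u^1+u^2$ with $u^0=S_{K/4}u$ and $u^2=u-S_{N/4}u$. Split $v$ in the same way.

* The projection $P_{N,K}$ annihilates $(u^0+u^1)(v^0+v^1)$.
* By the $L^4$ bounds, $u^1v^2$, $u^2v^1$ and $u^2v^2$ have $L^2$ norm $O((NK)^{-1/2})$.
* In $P_{N,K}(u^0v^2)$, only frequencies of $v^2$ with $r\in[\frac34N,\frac94N]$ and $d\in[\frac34K,\frac94K]$ contribute. They lie in at most nine sets $E_{N',K'}$ with $N'\sim N$ and $K'\sim K$. Since $\|u^0\|_\infty\lesssim1$, this term is $O((NK)^{-1/2})$ in $L^2$. The term $u^2v^0$ is symmetric.

The last assertion follows from the power series. ∎

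Let $\omega_n=(|n|^2+1-\nu^2/4)^{1/2}$. Fix a smooth function $\theta_0$ that equals $1$ on $[0,2T]$ and $0$ on $[3T,\infty)$. Let $\mathcal I$ be convolution on $G$ with the kernel $\mathcal K$ whose spatial Fourier transform is
$$\theta_0(t)\,e^{-\nu t/2}\,\frac{\sin(\omega_nt)}{\omega_n},\qquad 0\le t<2\pi T.$$
If $f$ is supported in $D$, then $\mathcal If$ agrees on $[0,2T]$ with the usual Duhamel integral of $f$. Moreover,
$$|\widehat{\mathcal K}(\zeta)|\lesssim r(\zeta)^{-1}d(\zeta)^{-1}. \tag{2.2}$$
Indeed, $\widehat{\mathcal K}=(k(\tau-\omega_n)-k(\tau+\omega_n))/2i\omega_n$, where $k(\sigma)=\int_0^\infty e^{-i\sigma t-\nu t/2}\theta_0(t)\,dt$. This function satisfies $|k|\lesssim\langle\sigma\rangle^{-1}$ and $|k'|\lesssim\langle\sigma\rangle^{-2}$. Use the first bound if $|\tau|\le2\omega_n$, and the second otherwise.

For an interval $I\subset[0,T]$, define
$$\mathcal T_{\Lambda,I}F=\mathcal I(\mathbf 1_I\Theta_\Lambda F),\qquad \Theta_\Lambda=\gamma_\Lambda e^{i\beta\Pi_\Lambda\Psi}.$$

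**Theorem 3.** *Let $0<\beta^2<4\pi$. There is $\delta>0$ such that, for all $p<\infty$, all intervals $I\subset[0,T]$, all $j,j'\in\{0,1,2\}$ and all $\Lambda'\ge\Lambda$,*
$$\big\|\|\Pi_\Lambda^j\mathcal T_{\Lambda,I}\|_{\mathcal L}\big\|_{L^p_\omega}\lesssim|I|^\delta,\qquad \big\|\|\Pi^j_\Lambda\mathcal T_{\Lambda,I}-\Pi^{j'}_{\Lambda'}\mathcal T_{\Lambda',I}\|_{\mathcal L}\big\|_{L^p_\omega}\lesssim|I|^\delta\Lambda^{-\delta}.$$
*The two cutoffs may come from different families.*

The proof occupies Sections 3–5.

## 3. Products of independent waves

By a *Gaussian field with spectral measure $m$* we mean a real, centered, continuous Gaussian field $\phi$ on $D$ such that
$$\mathbb E\,\phi(z)\phi(z')=\int e^{i\sigma\cdot(z-z')}\,m(d\sigma).$$
Here $m$ is a finite symmetric positive measure on $\mathbb R\times\mathbb Z^2$, with total mass $|m|$. For a finite set $A\subset\widehat G$, let $Q_A$ be the Fourier projection onto $A$, and put
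$$A^+=A+([-1,1]\times\{0\}),\qquad \kappa(m,A)=\sup_{\eta\in\mathbb R\times\mathbb Z^2}m(\eta+A^+).$$
Clearly $\kappa(m,A)\le|m|$ and $\kappa(m*m',A)\le|m'|\,\kappa(m,A)$.

We use the noncommutative Khintchine inequality [LP]. Let $2\le p<\infty$, let $\mathfrak g_k$ be independent standard real Gaussians, and let $B_k$ be matrices. In the Schatten class $\mathfrak S_p$,
$$\Big\|\big\|\textstyle\sum_k\mathfrak g_kB_k\big\|_{\mathfrak S_p}\Big\|_{L^p_\omega}\lesssim_p\big\|(\sum_kB_k^*B_k)^{1/2}\big\|_{\mathfrak S_p}+\big\|(\sum_kB_kB_k^*)^{1/2}\big\|_{\mathfrak S_p}. \tag{3.1}$$

**Lemma 4 (flattenings).** *Let $\phi_1,\dots,\phi_q$ be independent Gaussian fields with spectral measures $m_1,\dots,m_q$. For $S\subset[q]=\{1,\dots,q\}$, let $m_S$ be the convolution of the $m_i$ with $i\in S$, where $m_\emptyset=\delta_0$. Put*
$$\kappa_*=\max_S\big(\kappa(m_S,A)\,\kappa(m_{S^c},A)\big)^{1/2}.$$
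*For deterministic $g\in L^\infty(D)$ and $f\in L^2(D)$, and for $2\le p<\infty$,*
$$\Big\|\int_Dfg\,\phi_1\cdots\phi_q\Big\|_{L^p_\omega}\lesssim_{p,q}\|g\|_\infty\,\kappa(m_{[q]},\{0\})^{1/2}\,\|f\|_2,$$
$$\big\|\|Q_A\,g\phi_1\cdots\phi_q\,Q_A\|_{\rm op}\big\|_{L^p_\omega}\lesssim_{p,q}\|g\|_\infty\,\kappa_*^{1-2/p}\Big(\#A\prod_i|m_i|^{1/2}\Big)^{2/p}.$$

*Proof.* Expand each field in an orthonormal basis of its Gaussian space: $\phi_i(z)=\sum_k\mathfrak g_{i,k}h_{i,k}(z)$. The real vectors $h_i(z)=(h_{i,k}(z))_k\in\ell^2$ satisfy $\langle h_i(z),h_i(z')\rangle=\mathbb E\phi_i(z)\phi_i(z')$. Define
$$Y_S(z)=(e^{-i\zeta\cdot z})_{\zeta\in A}\otimes\bigotimes_{i\in S}h_i(z),\qquad \mathsf Y_Sf=\int_Df(z)Y_S(z)\,dz .$$
We claim that
$$\|\mathsf Y_Sf\|^2\lesssim\kappa(m_S,A)\|f\|_2^2. \tag{3.2}$$
Let $\tilde f$ be the Fourier transform of $f$ on $\mathbb R\times\mathbb T^2$. Then
$$\|\mathsf Y_Sf\|^2=\int\sum_{\zeta\in A}|\tilde f(\zeta-\sigma)|^2\,m_S(d\sigma).$$
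The function $W=|\tilde f|^2+|\partial_\tau\tilde f|^2$ has integral $O(\|f\|_2^2)$ over $\mathbb R\times\mathbb Z^2$, because $f$ is supported in $D$. By the one-dimensional Sobolev inequality and bounded overlap,
$$\sum_{\zeta\in A}|\tilde f(\zeta-\sigma)|^2\lesssim\int W(\eta)\mathbf 1_{A^+}(\eta+\sigma)\,d\eta.$$
Integrating in $\sigma$ gives (3.2).

The second moment of $\int fg\phi_1\cdots\phi_q$ equals $\|\mathsf Y_{[q]}(fg)\|^2$ with $A=\{0\}$. All moments are equivalent on a fixed Wiener chaos, so the first estimate follows.

For vector-valued functions $Y,Y'$, put $\mathsf M(g;Y,Y')=\int_Dg(z)Y(z)Y'(z)^*\,dz$. Up to a constant, $\mathsf M(g;Y_\emptyset,Y_\emptyset)$ is the matrix of $Q_AgQ_A$. If $B_k=\mathsf M(gh_{i,k};Y,Y')$, the two terms on the right of (3.1) are the $\mathfrak S_p$ norms of
$$\mathsf M(g;Y\otimes h_i,Y')\quad\text{and}\quad\mathsf M(g;Y,Y'\otimes h_i).$$
Apply (3.1) to each field in turn, conditionally on the remaining ones. This gives
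$$\big\|\|Q_Ag\phi_1\cdots\phi_qQ_A\|_{\rm op}\big\|_{L^p_\omega}\lesssim\sum_S\|\mathsf M(g;Y_S,Y_{S^c})\|_{\mathfrak S_p}.$$
Each flattening factors as $\mathsf M(g;Y_S,Y_{S^c})=\mathsf Y_S\,g\,\mathsf Y_{S^c}^*$. By (3.2), its operator norm is $O(\|g\|_\infty\kappa_*)$. Its $\mathfrak S_2$ norm is at most
$$\int_D|g|\,\|Y_S\|\,\|Y_{S^c}\|\lesssim\|g\|_\infty\,\#A\prod_i|m_i|^{1/2}.$$
The inequality $\|\cdot\|_{\mathfrak S_p}\le\|\cdot\|_{\rm op}^{1-2/p}\|\cdot\|_{\mathfrak S_2}^{2/p}$ completes the proof. ∎

It is essential that the lemma asks nothing of $g$ except boundedness.

For real numbers $1\le M'\le M''\le\infty$, let $\Psi_{[M',M'')}$ be the part of $\Pi_\Lambda\Psi$ with $M'\le\langle n\rangle<M''$. Disjoint ranges give independent stationary fields. The covariance is
$$C_{[M',M'')}(t,x)=\frac1{4\pi^2}\sum_{M'\le\langle n\rangle<M''}\frac{\chi_\Lambda(n)^2}{\langle n\rangle^2}\,e^{-\nu|t|/2}\Big(\cos\omega_nt+\frac{\nu\sin\omega_n|t|}{2\omega_n}\Big)e^{in\cdot x}.$$
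By Bochner's theorem this field has a spectral measure $m_{[M',M'')}$, and
$$m_{[M',M'')}(\mathbb R\times\{n\})\le (M')^{-2},\qquad |m_{[M',M'')}|\le\tfrac1{2\pi}\log(M''/M')+O(1). \tag{3.3}$$

Solutions of $\partial_t^2w+\nu\partial_tw+(1-\Delta)w=0$ satisfy
$$\|w\|_{L^6([0,1]\times\mathbb T^2)}\lesssim\|(w,\partial_tw)(0)\|_{\mathcal H^{1/2}}. \tag{3.4}$$
This is Strichartz's Klein–Gordon estimate [S], applied to $e^{\nu t/2}w$ and transferred to the torus by finite speed of propagation. The covariance is even in $t$, and for $t\ge0$ it solves this equation with zero initial velocity. Hence
$$\|C_{[M',M'')}\|_{L^6([-1,1]\times\mathbb T^2)}\lesssim\Big(\sum_{\langle n\rangle\ge M'}\langle n\rangle^{-3}\Big)^{1/2}\lesssim (M')^{-1/2}. \tag{3.5}$$

**Lemma 5 (six waves spread off the cone).** *Let $1\le M'\le M''\le M$. Put*
$$m=m_{[M',M'')},\quad \bar m=m_{[M,2M)},\quad A=A_{R,K},\quad B=(M'')^2(M')^{-3},\quad\vartheta=\min(1,R/M).$$
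*Then*
$$\kappa(\bar m,\{0\})\lesssim M^{-2},\qquad\kappa(\bar m,A)\lesssim\vartheta^2,\qquad\kappa(m^{*6},A)\lesssim KB,$$
$$\kappa(\bar m*m^{*6},\{0\})\lesssim M^{-2}B,\qquad\kappa(\bar m*m^{*6},A)\lesssim\vartheta^2KB .$$

*Proof.* The first two bounds follow from (3.3).

Call a set $[\tau-1,\tau+1]\times\{n\}$ a *segment*. The Fourier transform of $2(1-|t|)_+$ is nonnegative, and it is at least $1$ on $[-1,1]$. So by (3.5), every segment has $m^{*6}$-measure at most a constant times
$$\int(1-|t|)_+\,|C_{[M',M'')}|^6\,dz\lesssim (M')^{-3}.$$
The measure $m^{*6}$ is supported in $|n|\le6M''$. There, any translate of $A^+$ is covered by $O(K(M'')^2)$ segments. This gives the third bound.

When $\bar m*m^{*6}$ is evaluated on a fixed segment, only $O((M'')^2)$ spatial frequencies of $\bar m$ contribute. Each has mass at most $M^{-2}$, which gives the fourth bound.

For $M\le R$, the fifth bound follows from the third and $|\bar m|\lesssim1$. For $M>R$ it follows from the fourth, since $A^+$ is covered by $O(KR^2)$ segments. ∎

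## 4. Estimates for the chaos

For a Gaussian field $\phi$, write $\mathcal E(\phi)=\exp(i\beta\phi+\frac{\beta^2}2\mathbb E\phi^2)$. This function has mean $1$ and deterministic modulus.

**Lemma 6.** *Let $\mathsf N$ be a continuous seminorm on $C(D)$. Let $\phi'$ be an independent copy of $\phi$, and let $g$ be a random element of $C(D)$ independent of $(\phi,\phi')$. For $p\ge1$,*
$$\big\|\mathsf N\big(g(\mathcal E(\phi)-1)\big)\big\|_{L^p_\omega}\le\frac{\pi\beta}2\,\big\|\mathsf N\big(g\phi'\mathcal E(\phi)\big)\big\|_{L^p_\omega}.$$

*Proof.* By Jensen's inequality, replacing $1$ by $\mathcal E(\phi')$ can only increase the left side. Put $\phi_\theta=\phi\sin\theta+\phi'\cos\theta$. Then
$$\mathcal E(\phi)-\mathcal E(\phi')=i\beta\int_0^{\pi/2}(\partial_\theta\phi_\theta)\,\mathcal E(\phi_\theta)\,d\theta .$$
For each $\theta$, the triple $(g,\phi_\theta,\partial_\theta\phi_\theta)$ has the law of $(g,\phi,\phi')$. Apply Minkowski's inequality. ∎

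The next result holds up to $6\pi$.

**Proposition 7.** *Let $0<\beta^2<6\pi$, $\alpha_+<a<\frac32$ and $p<\infty$. For deterministic $f$, intervals $I\subset[0,T]$, $K\le R$ and $\Lambda'\ge\Lambda$,*
$$\Big\|\int_D\Theta_\Lambda f\Big\|_{L^p_\omega}\lesssim\|f\|_{L^2_tH_x^{a-3/2}}, \tag{4.1}$$
$$\Big\|\int_D(\Theta_\Lambda-\Theta_{\Lambda'})f\Big\|_{L^p_\omega}\lesssim\Lambda^{a-3/2}\|f\|_2, \tag{4.2}$$
$$\big\|\|Q_{R,K}\mathbf 1_I\Theta_\Lambda Q_{R,K}\|_{\rm op}\big\|_{L^p_\omega}\lesssim R^{a-1/2}K^{1/2}. \tag{4.3}$$

*Proof.* We may take $p$ as large as we like. For real $h\ge1$, put $\Theta^{h}=\mathcal E(\Psi_{[1,h)})$. By (3.3), $|\Theta^h|\lesssim h^\alpha$. We have the finite decomposition
$$\Theta_\Lambda=1+\sum_MZ_M,\qquad Z_M=\Theta^{2M}-\Theta^M=\Theta^M\big(\mathcal E(\psi)-1\big),\qquad\psi=\Psi_{[M,2M)}. \tag{4.4}$$
Let $\mathsf N(F)$ be either $|\int_DFf|$ or $\|Q_{R,K}\mathbf 1_IFQ_{R,K}\|_{\rm op}$.

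**Step 1: a finite expansion.** Fix $M$ and a large integer $J$. Put $M_j=M^{j/J}$ and $\psi_j=\Psi_{[M_{j-1},M_j)}$ for $1\le j\le J$. Then $\Theta^{M_j}=\Theta^{M_{j-1}}\mathcal E(\psi_j)$. With $\psi'$ an independent copy of $\psi$, Lemma 6 gives
$$\|\mathsf N(Z_M)\|_{L^p_\omega}\lesssim\big\|\mathsf N\big(\psi'\mathcal E(\psi)\Theta^{M_J}\big)\big\|_{L^p_\omega}.$$
Let $\psi_j^{(1)},\psi_j^{(2)},\dots$ be fresh independent copies of $\psi_j$. If $g$ is independent of $\psi_j$ and of these copies, eleven applications of Lemma 6 give
$$\big\|\mathsf N(g\mathcal E(\psi_j))\big\|_{L^p_\omega}\lesssim\sum_{k=0}^{10}\big\|\mathsf N\big(g\psi_j^{(1)}\cdots\psi_j^{(k)}\big)\big\|_{L^p_\omega}+\big\|\mathsf N\big(g\psi_j^{(1)}\cdots\psi_j^{(11)}\mathcal E(\psi_j)\big)\big\|_{L^p_\omega}.$$

Apply this with $j=J$. Call the last term *stopped at $j$* and do not expand it further. In the other terms the factor $\mathcal E(\psi_j)$ has disappeared, and we repeat the procedure with $j-1$. Continue down to $j=1$.

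We obtain at most $12^J$ terms $\|\mathsf N(g\phi_1\cdots\phi_q)\|_{L^p_\omega}$ with $q\le10J+2$. In each term, $g,\phi_1,\dots,\phi_q$ are independent, $\phi_1=\psi'$, and every $\phi_i$ has spectral mass $O(\log2M)$. There are two kinds of terms.

* In a term that never stops, $g=\mathcal E(\psi)$, so $|g|\lesssim1$.
* In a term stopped at $j$, $g=\mathcal E(\psi)\Theta^{M_j}$, so $|g|\lesssim M_j^\alpha$. Eleven of the $\phi_i$ are copies of $\psi_j$.

**Step 2: bounds for each term.** Condition on $g$ and apply Lemma 4. For a term stopped at $j$, use Lemma 5 with $M'=M_{j-1}$ and $M''=M_j$. Then $B=M^{3/J}/M_j$, so
$$\|g\|_\infty B^{1/2}\lesssim M_j^{\alpha-1/2}M^{3/(2J)}\le M^{\alpha_+-1/2+3/(2J)}.$$
Fields that are not used in Lemma 5 cost only their masses. Put
$$\Gamma_M=(\log2M)^{5J+1}M^{\alpha_+-1/2+3/(2J)}.$$

For the scalar seminorm, the fourth bound of Lemma 5 gives $O(M^{-1}\Gamma_M\|f\|_2)$.

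For the operator seminorm, fix $S$. At least six of the eleven copies lie in $S$, or at least six lie in $S^c$. If $\psi'$ lies on the same side as these six, use the fifth bound of Lemma 5. Otherwise, multiply the second and third bounds. In both cases
$$\|g\|_\infty\kappa_*\lesssim\vartheta K^{1/2}\Gamma_M .$$
For terms that never stop, the first two bounds of Lemma 5 give the same two conclusions, because $\alpha_+\ge\frac12$.

Since $\#A_{R,K}\lesssim R^3$, $\alpha<\frac32$ and $\vartheta\ge1/M$, we also have
$$\|g\|_\infty\,\#A_{R,K}\prod_i|m_i|^{1/2}\lesssim(RM)^3\,\vartheta K^{1/2}\Gamma_M.$$
Lemma 4 therefore bounds each operator term by a constant times $(RM)^{6/p}\vartheta K^{1/2}\Gamma_M$.

Fix $0<\varepsilon<(a-\alpha_+)/2$, and take $J$ and $p$ large. We have shown that
$$\Big\|\int_DZ_Mf\Big\|_{L^p_\omega}\lesssim M^{\alpha_+-3/2+\varepsilon}\|f\|_2, \tag{4.5}$$
$$\big\|\|Q_{R,K}\mathbf 1_IZ_MQ_{R,K}\|_{\rm op}\big\|_{L^p_\omega}\lesssim(RM)^\varepsilon\min(1,R/M)\,M^{\alpha_+-1/2}K^{1/2}. \tag{4.6}$$

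**Step 3: summation.** Summing (4.6) over $M$ gives (4.3). The terms $Z_M$ with $4M\le\Lambda$ are the same for both cutoffs, so (4.5) gives (4.2).

For (4.1), let $f_N$ be the part of $f$ with $N\le\langle n\rangle<2N$, and choose a dyadic $M\sim N^{1-\varepsilon}$. By (4.5),
$$\Big\|\int_D(\Theta_\Lambda-\Theta^M)f_N\Big\|_{L^p_\omega}\lesssim N^{\alpha_+-3/2+2\varepsilon}\|f_N\|_2 .$$
A spatial derivative of order $k\ge1$ of $\Psi_{[1,M)}$ is Gaussian with standard deviation $O(M^k)$. The chain rule therefore gives $\|(1-\Delta)^k\Theta^M(z)\|_{L^p_\omega}\lesssim M^{\alpha+2k}$. Integrating by parts, with $k$ large,
$$\Big\|\int_D\Theta^Mf_N\Big\|_{L^p_\omega}\lesssim M^\alpha(M/N)^{2k}\|f_N\|_2\lesssim N^{-1}\|f_N\|_2 .$$
Sum over $N$, using $\alpha_++2\varepsilon<a$. ∎

## 5. Proof of Theorem 3

Now $\alpha<1$. Fix $a\in(\alpha_+,1)$ and put $c=(1-a)/2$. It suffices to treat $p\ge3/c$.

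Let $V$ be $\mathbf 1_I\Theta_\Lambda$ or $\mathbf 1_I(\Theta_\Lambda-\Theta_{\Lambda'})$. Let $b$ be a deterministic spatial Fourier multiplier with symbol bounded by $1$. We estimate the blocks
$$\mathcal B=P_N\,b\,\mathcal I\,V\,P_{L,K},\qquad K\le L,\qquad R=\max(N,L).$$
Let $\|F\|_{\mathcal A}\le1$, so that $\|P_{L,K}F\|_2\le(LK)^{-1/2}$. The random variables $Y_1,Y_2$ below do not depend on $F$.

**The $L^2$ bounds.** Put
$$Y_1=\sum_{K'\le R}(K')^{-1/2}\|Q_{R,K'}VQ_{R,K'}\|_{\rm op}.$$
By (4.3), $\|Y_1\|_{L^p_\omega}\lesssim R^{a-1/2}\log2R$.

If $P_{N',K'}P_N\ne0$, then $N'\sim N$, and both $E_{N',K'}$ and $E_{L,K}$ lie in $A_{R,\max(K,K')}$. By (2.2),
$$\|P_{N',K'}\mathcal BF\|_2\lesssim\frac{\max(K,K')^{1/2}}{NK'(LK)^{1/2}}\,Y_1\le\frac{Y_1}{N(LK')^{1/2}}.$$
Therefore
$$\sup_{N',K'}(N'K')^{1/2}\|P_{N',K'}\mathcal BF\|_2\lesssim R^{-1/2}Y_1,\qquad\|\mathcal BF\|_2\lesssim N^{-1}L^{-1/2}Y_1. \tag{5.1}$$

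**The $L^\infty$ bound.** Let $\mathcal K_N$ be the kernel of $P_Nb\,\mathcal I$. By Cauchy–Schwarz, $|\mathcal BF(z)|\lesssim(LK)^{-1/2}H(z)$, where
$$H(z)^2=\sum_{\zeta'\in E_{L,K}}\Big|\int_DV(y)\,\mathcal K_N(z-y)\,e^{i\zeta'\cdot y}\,dy\Big|^2 .$$
Apply Minkowski's inequality, then (4.1) and Plancherel's theorem to each integral. By (2.2), $\sum_\tau|\widehat{\mathcal K_N}(\tau,n)|^2\lesssim N^{-2}\mathbf 1_{|n|\le N}$. Hence
$$\|H(z)\|_{L^p_\omega}^2\lesssim\frac K{N^2}\sum_{|n|\le N,\ |n'|\le2L}\langle n-n'\rangle^{2a-3}\lesssim\frac K{N^2}\min(N,L)^2R^{2a-1}=KL^2R^{2a-3}.$$
Here we used $a>\frac12$. Put $Y_2=RL^{-1}K^{-1/2}N^{3/p}\|H\|_{L^p(G)}$. Bernstein's inequality and Fubini's theorem give
$$\|\mathcal BF\|_\infty\lesssim L^{1/2}R^{-1}Y_2\le R^{-1/2}Y_2,\qquad\|Y_2\|_{L^p_\omega}\lesssim R^{a-1/2+3/p}. \tag{5.2}$$

**The $L^4$ bound.** When we interpolate between (5.1) and (5.2), the powers of $L$ cancel:
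$$N^{1/2}\|\mathcal BF\|_4\le\big(N\|\mathcal BF\|_2\,\|\mathcal BF\|_\infty\big)^{1/2}\lesssim R^{-1/2}(Y_1Y_2)^{1/2}.$$
We have now bounded all three parts of (2.1). Thus $\|\mathcal B\|_{\mathcal L}\lesssim R^{-1/2}(Y_1+Y_2)$, and
$$\big\|\|\mathcal B\|_{\mathcal L}\big\|_{L^p_\omega}\lesssim R^{-c}. \tag{5.3}$$

**Smallness.** Let $e(V)=\sup_\zeta\|\widehat V(\zeta)\|_{L^p_\omega}$. By (4.1) and (4.2), $e(V)\lesssim|I|^{1/2}$ for the first choice of $V$, and $e(V)\lesssim\Lambda^{-1/2}$ for the second.

The Fourier matrix of $\mathcal B$ has $O(R^6)$ nonzero entries, and $\|e^{i\zeta\cdot z}\|_{\mathcal A}\lesssim r(\zeta)$. So the left side of (5.3) is also $O(R^7e(V))$. A weighted geometric mean of the two bounds gives
$$\big\|\|\mathcal B\|_{\mathcal L}\big\|_{L^p_\omega}\lesssim R^{-c/2}e(V)^{c/16}.$$
There are $O(\log^22R)$ blocks for each $R$. Hence the blocks are absolutely summable in operator norm, almost surely and in $L^p_\omega$. Their sum is $b\,\mathcal IV$, because $V$ is a bounded function and the decomposition holds in $L^2(G)$. In particular, this operator is a norm limit of finite random Fourier matrices, and so is strongly measurable.

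This proves the first estimate of Theorem 3. For the second, write the difference as
$$\Pi_\Lambda^j(\mathcal T_{\Lambda,I}-\mathcal T_{\Lambda',I})+(\Pi^j_\Lambda-\Pi^{j'}_{\Lambda'})\mathcal T_{\Lambda',I}.$$
The first term is $O(\Lambda^{-c/32})$ in $L^p_\omega$. In the second, only blocks with $N\ge\Lambda/2$ occur, so by (5.3) it is $O(\Lambda^{-c/2})$. Taking the geometric mean with the first estimate proves the theorem with $\delta=c/64$. ∎

## 6. Proof of Theorem 1

### 6.1 The Gibbs measure

The following lemma is known [ORSW2]. We include a short martingale proof, in the spirit of [LRV], that covers our cutoffs and both signs of $\lambda$.

**Lemma 8.** *The densities $f_\Lambda=d\rho_\Lambda/d\mu$ and their inverses are bounded in every $L^q(\mu)$, $q<\infty$. The densities converge in $L^q(\mu)$ to a positive limit that does not depend on the cutoffs.*

*Proof.* By (4.4), the exponent in (1.2) is a fixed constant plus $\sum_MX_M$, where $X_M=\frac\lambda\beta\operatorname{Re}\int Z_M(0,x)\,dx$.

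Condition on the modes with $\langle n\rangle<M$. Then $X_M$ is a centered function of the standard Gaussian coordinates of $\Psi_{[M,2M)}(0)$. These coordinates are mapped into $L^2(\mathbb T^2)$ with norm at most $1/M$, and $|\Theta^{2M}|\lesssim M^\alpha$. So $X_M$ has Lipschitz constant $O(M^{\alpha-1})$.

By Gaussian concentration, $\|X_M\|_{L^2_\omega}\lesssim M^{\alpha-1}$, and for real $q$ the conditional expectation of $e^{qX_M}$ is at most $\exp(Cq^2M^{2\alpha-2})$. Since $\alpha<1$, all exponential moments of $\sum_MX_M$ are bounded uniformly in $\Lambda$. The sums converge in $L^2_\omega$ as $\Lambda\to\infty$, because $X_M$ does not depend on the cutoff once $\Lambda\ge4M$. Uniform integrability gives the claims. ∎

Let $\mathbb P_\Lambda=f_\Lambda\mathbb P$. Under $\mathbb P_\Lambda$, the process $u_\Lambda$ is stationary. By Cauchy–Schwarz, every event $E$ satisfies
$$\mathbb P_\Lambda(E)\lesssim\mathbb P(E)^{1/2},\qquad\mathbb P(E)\lesssim\mathbb P_\Lambda(E)^{1/2}. \tag{6.1}$$

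### 6.2 The limiting equation

Let $\mathcal D_\ell$ be the partition of $[0,T]$ into $2^\ell$ equal closed intervals $I_0,I_1,\dots$, in increasing order. For a family $\mathcal S=(\mathcal S_I)$ of operators indexed by all these intervals, put
$$[\mathcal S]=\sum_{\ell\ge0}\max_{I\in\mathcal D_\ell}\|\mathcal S_I\|_{\mathcal L}.$$
Take $p>1/\delta$. By Theorem 3, the families $\Pi^j_\Lambda\mathcal T_\Lambda$ converge in $L^p_\omega$ for this norm, at rate $\Lambda^{-\delta}$. The limit $\mathcal T$ depends neither on $j$ nor on the cutoffs. Since $\sum_\Lambda\Lambda^{-p\delta}<\infty$, almost surely
$$[\mathcal T]<\infty,\qquad[\Pi_\Lambda^j\mathcal T_\Lambda-\mathcal T]\to0\quad(j=0,1,2). \tag{6.2}$$

All these families are additive in $I$. They are also *causal*, in the following sense: $\mathcal S_IF$ vanishes on $[0,\min I]\times\mathbb T^2$, and it depends only on the restriction of $F$ to $I\times\mathbb T^2$. Both properties are clear at finite cutoff and pass to the limit.

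The limiting equation is
$$v=-\lambda\operatorname{Im}\mathcal T_{[0,T]}\big(e^{i\beta v}\big). \tag{6.3}$$
At finite cutoff, define on $G$
$$w_\Lambda=-\lambda\gamma_\Lambda\Pi_\Lambda^2\,\mathcal I\big(\mathbf 1_{[0,T]}\sin(\beta\Pi_\Lambda u_\Lambda)\big).$$
This function has finitely many spatial modes, so (2.2) gives $w_\Lambda\in H^2(G)\subset\mathcal A$. On $D$ it equals $\Pi_\Lambda(u_\Lambda-\Psi)$. Hence
$$w_\Lambda=\Phi_{\Lambda,[0,T]}(w_\Lambda),\qquad\text{where}\quad\Phi_{\Lambda,I}(w)=-\lambda\operatorname{Im}\Pi^2_\Lambda\mathcal T_{\Lambda,I}(e^{i\beta w}).$$

### 6.3 A global bound

**Lemma 9.** *For every $q<\infty$, $\sup_\Lambda\mathbb E\|w_\Lambda\|_{\mathcal A}^q<\infty$.*

*Proof.* Fix $\ell$ and write $w_\Lambda=\sum_kw_{\Lambda,k}$, where
$$w_{\Lambda,k}=\Phi_{\Lambda,I_k}(w_\Lambda)=-\lambda\gamma_\Lambda\Pi^2_\Lambda\,\mathcal I\big(\mathbf 1_{I_k}\sin(\beta\Pi_\Lambda u_\Lambda)\big).$$
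By stationarity and translation invariance, the $2^\ell$ variables $\|w_{\Lambda,k}\|_{\mathcal A}$ have the same law under $\mathbb P_\Lambda$.

By causality, $w_{\Lambda,0}$ solves $w=\Phi_{\Lambda,I_0}(w)$. This equation has at most one continuous real solution. Indeed, on $I_0$ it is a Volterra equation with bounded kernel and Lipschitz nonlinearity, and the values on $I_0$ determine all the others.

Suppose $\|\Pi_\Lambda^2\mathcal T_{\Lambda,I_0}\|_{\mathcal L}$ is below a small fixed constant. By Lemma 2, $\Phi_{\Lambda,I_0}$ is then a contraction of the real unit ball of $\mathcal A$, so $\|w_{\Lambda,0}\|_{\mathcal A}\le1$. Theorem 3 therefore gives $\mathbb P(\|w_{\Lambda,0}\|_{\mathcal A}>1)\lesssim2^{-\ell p\delta}$.

By (6.1) and a union bound under $\mathbb P_\Lambda$,
$$\mathbb P\big(\|w_\Lambda\|_{\mathcal A}>2^\ell\big)\lesssim\big(2^\ell\,2^{-\ell p\delta/2}\big)^{1/2}.$$
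Since $p$ is arbitrary, the lemma follows. ∎

### 6.4 Convergence

**Lemma 10 (stability).** *For every $B<\infty$ there are $c_B,C_B>0$ with the following property. Let $(\mathcal S_I)$ and $(\mathcal S'_I)$, $I\in\mathcal D_\ell$, be causal. Put $\Phi_I(w)=-\lambda\operatorname{Im}\mathcal S_I(e^{i\beta w})$, and define $\Phi'_I$ likewise. Suppose that*
$$w=\sum_I\Phi_I(w),\qquad\|w\|_{\mathcal A}\le B,\qquad\max_I\|\mathcal S'_I\|_{\mathcal L}\le c_B .$$
*Suppose also that $\varepsilon=\max_I\|\mathcal S_I-\mathcal S'_I\|_{\mathcal L}$ satisfies $2^{\ell+1}C_B\,\varepsilon\le1$. Then the equation $w'=\sum_I\Phi'_I(w')$ has a solution with $\|w'-w\|_{\mathcal A}\le2^{\ell+1}C_B\,\varepsilon$.*

*Proof.* By Lemma 2, we can choose $c_B$ so that each $\Phi'_I$ is $\frac12$-Lipschitz on the ball of radius $B+1$. We can also choose $C_B$ so that $\|\Phi'_I(w)-\Phi_I(w)\|_{\mathcal A}\le C_B\varepsilon$.

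Put $y_0=0$. Given $y_k$, let $y_{k+1}$ be the fixed point of the contraction
$$y\mapsto y_k+\Phi'_{I_k}(w+y)-\Phi_{I_k}(w)$$
in the real ball of radius $2(\|y_k\|_{\mathcal A}+C_B\varepsilon)$. By induction, $\|y_k\|_{\mathcal A}\le(2^{k+1}-2)C_B\varepsilon$, so all these radii are at most $1$.

Set $w'=w+y_{2^\ell}$. By causality, $y_{2^\ell}=y_{k+1}$ on $I_k$, and so $\Phi'_{I_k}(w+y_{k+1})=\Phi'_{I_k}(w')$. Summing the fixed point equations gives $w'=\sum_k\Phi'_{I_k}(w')$. ∎

*Proof of Theorem 1(a).* By Lemma 9 and Fatou's lemma, almost surely there are $B<\infty$ and a sequence $\Lambda_i\to\infty$ with $\|w_{\Lambda_i}\|_{\mathcal A}\le B$. Fix such a realization for which (6.2) also holds. Choose $\ell$ with $\max_{I\in\mathcal D_\ell}\|\mathcal T_I\|_{\mathcal L}<c_B$.

For large $i$ and every $\Lambda\ge\Lambda_i$, apply Lemma 10 with $\mathcal S=\Pi^2_{\Lambda_i}\mathcal T_{\Lambda_i}$ and $\mathcal S'=\Pi_\Lambda^2\mathcal T_\Lambda$. By uniqueness at finite cutoff, $w'=w_\Lambda$. Thus
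$$\sup_{\Lambda\ge\Lambda_i}\|w_\Lambda-w_{\Lambda_i}\|_{\mathcal A}\to0\qquad(i\to\infty).$$
So the whole sequence $w_\Lambda$ converges in $\mathcal A$. By (6.2), its limit $v$ solves (6.3).

Let $v_\Lambda=u_\Lambda-\Psi$. For $t\in[0,T]$, put
$$v_\Lambda^t=-\lambda\operatorname{Im}\Pi_\Lambda\mathcal T_{\Lambda,[0,t]}(e^{i\beta w_\Lambda}).$$
Then $v_\Lambda=v^T_\Lambda$ on $D$, and $v^T_\Lambda\to v$ in $\mathcal A$. This gives uniform convergence.

If $t/T$ is a dyadic rational, then $[0,t]$ can be partitioned using at most one interval from each $\mathcal D_\ell$. By (6.2), $v^t_\Lambda$ is therefore Cauchy in $\mathcal A$, uniformly over such $t$. On $[t,t+1]\subset[0,2T]$, the function $v_\Lambda^t$ solves the homogeneous linear equation with data $(v_\Lambda,\partial_tv_\Lambda)(t)$. Since $\omega_n\ge\sqrt3/2$,
$$\int_0^1|c_+e^{i\omega_nt'}+c_-e^{-i\omega_nt'}|^2dt'\ge\Big(1-\frac{|\sin\omega_n|}{\omega_n}\Big)(|c_+|^2+|c_-|^2)\gtrsim|c_+|^2+|c_-|^2 .$$
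Applying this to each Fourier mode gives, for $s<\frac12$,
$$\big\|(v_\Lambda-v_{\Lambda'},\partial_tv_\Lambda-\partial_tv_{\Lambda'})(t)\big\|_{\mathcal H^s}\lesssim\|v^t_\Lambda-v^t_{\Lambda'}\|_{L^2([t,t+1];H^s)}\lesssim\|v_\Lambda^t-v^t_{\Lambda'}\|_{\mathcal A}.$$
The left side is continuous in $t$. Hence $(v_\Lambda,\partial_tv_\Lambda)$ is Cauchy in $C([0,T];\mathcal H^s)$.

The functions $v_\Lambda$ do not depend on $T$, so the limits for different integers $T$ agree on their common time interval. Finally, the linear solution $(\Psi,\partial_t\Psi)$ is almost surely continuous in $\mathcal H^{-\varepsilon}$. ∎

### 6.5 Uniqueness and invariance

*Proof of Theorem 1(b).* Let $v,v'\in\mathcal A$ be real solutions of (6.3). By Lemma 2, $e^{i\beta v'}-e^{i\beta v}=W(v'-v)$, where
$$W=i\beta\int_0^1e^{i\beta(v+\theta(v'-v))}\,d\theta\in\mathcal A.$$
For the partition $\mathcal D_\ell$, put $y_k=-\lambda\operatorname{Im}\sum_{i<k}\mathcal T_{I_i}(W(v'-v))$. By causality, $v'-v=y_{k+1}$ on $I_k$, and so
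$$y_{k+1}=y_k-\lambda\operatorname{Im}\mathcal T_{I_k}(Wy_{k+1}).$$
For large $\ell$, (6.2) gives $\|y_{k+1}\|_{\mathcal A}\le\|y_k\|_{\mathcal A}+\frac12\|y_{k+1}\|_{\mathcal A}$. Since $y_0=0$, all $y_k$ vanish, and $v'=v$.

Because $\mathcal T$ does not depend on the cutoffs, neither does $v$. ∎

*Proof of Theorem 1(c).* Let $\Omega$ be the Polish space of data in $\mathcal H^{-1}$ and noise paths. Write $U^\Lambda_t=(u_\Lambda,\partial_tu_\Lambda)(t)$, and define maps of $\Omega$ by
$$\Sigma^\Lambda_t=(U_t^\Lambda,\xi(t+\cdot)),\qquad\Sigma_t=(U_t,\xi(t+\cdot)).$$
The map $\Sigma^\Lambda_t$ preserves $\mathbb P_\Lambda$, and $\Sigma_t^\Lambda\to\Sigma_t$ almost surely. By Lemma 8, $f_\Lambda\to f=d\rho/d\mu$ in $L^1$. Testing against bounded continuous functions shows that $\Sigma_t$ preserves $f\mathbb P$. This proves invariance.

By (6.1), $\mathbb P(\Sigma^\Lambda_{t'}\in E)\lesssim\mathbb P(E)^{1/4}$ uniformly in $\Lambda$. The same bound holds for $\Sigma_{t'}$.

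Approximate $U_t$ in probability by a continuous map $h:\Omega\to\mathcal H^{-1}$. Then $h\circ\Sigma^\Lambda_{t'}\to h\circ\Sigma_{t'}$ almost surely. By the bound just stated, $(U_t-h)\circ\Sigma_{t'}$ is small in probability, and so is $(U^\Lambda_t-h)\circ\Sigma^\Lambda_{t'}$ for large $\Lambda$. Hence $U^\Lambda_t\circ\Sigma^\Lambda_{t'}\to U_t\circ\Sigma_{t'}$ in probability. Now pass to the limit in the identity $U^\Lambda_{t+t'}=U^\Lambda_t\circ\Sigma^\Lambda_{t'}$. ∎

## 7. The range in Theorem 3 is sharp

**Proposition 11.** *If $\beta^2\ge4\pi$, then $\mathbb E\|\mathcal T_{\Lambda,[0,1]}\|^2_{\mathcal L}\gtrsim\log\Lambda$ for large $\Lambda$.*

*Proof.* Put $\mathcal S=\mathcal T_{\Lambda,[0,1]}$, $z_0=(1,0)$ and $C=C_{[1,\infty)}$. Then $|\mathcal S(\overline{\mathcal S1})(z_0)|\lesssim\|\mathcal S\|_{\mathcal L}^2$, and
$$\mathbb E\,\mathcal S(\overline{\mathcal S1})(z_0)=\iint_{([0,1]\times\mathbb T^2)^2}\mathcal K(z_0-z)\,\mathcal K(z-z')\,e^{\beta^2C(z-z')}\,dz'\,dz .$$
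For $|t|\le1$, the kernel is the fundamental solution
$$\mathcal K(t,x)=e^{-\nu t/2}\,\frac{\cos\big(\omega_0\sqrt{t^2-|x|^2}\big)}{2\pi\sqrt{t^2-|x|^2}}\,\mathbf 1_{|x|<t}.$$
Since $\omega_0\le1$, it is nonnegative there, and it is $\gtrsim1/t$ inside the cone.

For dyadic $4\le M\le\Lambda/2$, let $O_M=\{1/M<t<2/M,\ |x|<t\}$. These sets are disjoint and have volume comparable to $M^{-3}$.

On $O_M$ we have $C_{[1,M)}\ge\frac1{2\pi}\log M-O(1)$, because this holds at the origin and $|\nabla_{t,x}C_{[1,M)}|\lesssim M$. By (3.5) and Hölder's inequality, the average of $|C_{[M,\infty)}|$ over $O_M$ is $O(1)$. Jensen's inequality gives
$$\int_{O_M}\mathcal K\,e^{\beta^2C}\gtrsim M\cdot M^{-3}\cdot M^{2\alpha}\ge1 .$$
Restrict the outer integral to times in $[\frac12,1]$ and sum over $M$. ∎
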